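# Colored sl(N) homology of two-bridge links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integral colored sl(N) homology of every two-bridge link, with any exterior power labels, is isomorphic to the cohomology of its space of SU(N) representations. The same holds equivariantly. We also compute the triply graded reduced colored HOMFLY homology of every two-bridge knot, and deduce the doubly graded exponential growth conjecture of Gorsky, Gukov and Stošić for these knots.

## 1. Introduction

Let $\mathcal L$ be an oriented link whose components are labeled by integers $0\le c\le N$. Write $KR_N$, $KR_{U(N)}$ and $\overline{KR}_N$ for its integral, equivariant and reduced colored sl(N) homology, with the conventions of Wang [W1].

Let $\mathcal R_N(\mathcal L)$ be the space of homomorphisms $\pi_1(S^3\setminus\mathcal L)\to SU(N)$ that send each meridian labeled $c$ to a conjugate of
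$$\Phi_c=e^{c\pi i/N}\,\mathrm{diag}(-I_c,I_{N-c}).$$
Let $\overline{\mathcal R}_N(\mathcal L)$ be the subspace where the meridian at a basepoint goes to $\Phi_c$ itself.

**Previous results.** For $N=2$, the coincidence $KR_N\cong H^*(\mathcal R_N)$ was observed by Kronheimer–Mrowka [KM] and Jacobsson–Rubinsztein [JR]; Lewallen [Le] treats two-bridge links. Rasmussen [R1, R2] computed the uncolored reduced homologies of two-bridge knots over $\mathbb Q$. For general labels, Wang proved the coincidence for the trefoil and the Hopf link [W1]. He later computed the homology of $T(2,2m+1)$ [W3], using explicit minimal complexes of two-strand braids [W2].

Gorsky, Gukov and Stošić [GGS] conjectured that the reduced colored HOMFLY homology of two-bridge knots and torus knots grows exactly exponentially in the color; see also [We1, Conjecture 2]. Wedrich proved an analogue for the chain objects of rational tangles [We1] and an exponential lower bound for all knots [We2]. Conners [C] proved the doubly graded conjecture for positive torus knots, and Xu [X] gave a closed formula for the bottom row for $T(2,2m+1)$. To my knowledge, both problems were open for general two-bridge knots.

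**Theorem A.** *Let $\mathcal L$ be a two-bridge knot or link, with any orientation and labels. Then*
$$KR_N(\mathcal L)\cong H^*(\mathcal R_N(\mathcal L);\mathbb Z),\qquad KR_{U(N)}(\mathcal L)\cong H^*_{U(N)}(\mathcal R_N(\mathcal L);\mathbb Z),$$
*as abelian groups and as $H^*(BU(N))$-modules respectively. Put a basepoint on a component whose label $c$ minimizes $\min(c,N-c)$. Then the first isomorphism is $H^*(\mathrm{Gr}(c,N))$-linear, and $\overline{KR}_N(\mathcal L)\cong H^*(\overline{\mathcal R}_N(\mathcal L);\mathbb Z)$.*

Let $K^a$ be a zero-framed knot labeled $a$. By [We2, Theorem 2], its reduced colored HOMFLY homology collapses to its reduced sl(N) homology for large $N$. We normalize its Poincaré polynomial $\mathcal P_a(A,q,h)$ so that $\mathcal P_a(q^N,q,h)$ is the Poincaré polynomial of $\overline{KR}_N(K^a)$ for large $N$.

**Theorem B.** *Let $K$ be a two-bridge knot of determinant $p$.*

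1. *$\overline{KR}_N(K^a)$ is free abelian of rank $p^{\min(a,N-a)}$.*
2. *For all $N\ge 2a$ its Poincaré polynomial is $\mathcal P_a(q^N,q,h)$, and it is given by formula (7.1).*
3. *$\mathcal P_a(A,1,h)=\mathcal P_1(A,1,h)^a$.*

The isomorphisms in Theorem A are ungraded. They come from a graded decomposition of the equivariant complex (Theorem 5.1), whose individual shifts we do not make explicit. We do not address the quadruply graded conjectures of [GGS].

**Method.** As in [R1, We1], we induct along Euclid's algorithm, but we never compute a minimal complex. We split a labeled strand into strands labeled 1 and move them one at a time. When the variables on these strands are generic, the strands decouple (§4), in the spirit of Rose–Wedrich [RW]. A torsion-freeness lemma (§2) and an explicit quasi-inverse (§5) carry the generic answer back to the integers.

## 2. A splitting criterion

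For generic monic polynomials $f,g,\dots$ in $t$ of specified degrees, $\mathbb Z[f,g,\dots]$ denotes the polynomial ring on their non-leading coefficients, graded by $\deg t=2$. Fix $1\le a\le N/2$ and put
$$S=\mathbb Z[f],\qquad J=\mathbb Z[f,\bar f],\qquad \deg f=a,\quad \deg\bar f=N-a.$$
Thus $J=H^*(BU(a)\times BU(N-a))$. It is free over $H^*(BU(N))=\mathbb Z[P]$, where $P=f\bar f$. For $0\le m\le a$ define a finite $J$-algebra
$$M_m=\mathbb Z[e,f',\bar f'],\qquad f=ef',\quad \bar f=e\bar f',\quad \deg e=m.$$
A complex of graded $J$-modules is **standard** if it is quasi-isomorphic to a finite direct sum of shifts of the $M_m$.

Let $\mathbb F=\mathbb Q(\lambda_1,\dots,\lambda_a)$, a flat $S$-algebra through $f=\prod(t-\lambda_i)$. Write $X_{\mathbb F}=X\otimes_S\mathbb F$. *Torsion-free* always means torsion-free over $S$. We use the following consequence of the Auslander–Buchsbaum formula.

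**(2.1)** If $R\subset R'$ is a finite extension of positively graded polynomial rings over $\mathbb Z$, then a finitely generated graded $R'$-module that is projective over $R$ is free over $R'$.

Over a polynomial ring $\mathbb F[w_1,\dots,w_n]$, a *coordinate module* is the ring $\mathcal O_Y$ of functions on a coordinate subspace $Y$. The *fiber* of a complex $X$ at an $\mathbb F$-point $\xi$ is $H(X\otimes^L\mathbb F_\xi)$. Its total dimension is $d_\xi(X)$.

**Lemma 2.1.** *$\mathrm{Ext}^*(\mathcal O_Y,\mathcal O_{Y'})$ is free over $\mathcal O_{Y\cap Y'}$. If a class induces zero on the fibers at all points of a coordinate subspace with ideal $\mathfrak a$, then it lies in $\mathfrak a\cdot\mathrm{Ext}^*$.*

*Proof.* In one variable the modules are $\mathbb F[w]$ and $\mathbb F$. In each of the four cases, the Koszul resolution shows that $\mathrm{Ext}^*$ is free over $\mathcal O_{Y\cap Y'}$ and that $\mathrm{Ext}^*\otimes\mathbb F_\xi$ acts faithfully on fibers for $\xi\in Y\cap Y'$. Both properties pass to tensor products. The last assertion follows because $\mathbb F$ is infinite. ∎

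The values $\bar f(\lambda_i)$ are part of a coordinate system on $J_{\mathbb F}$, and
$$(M_m)_{\mathbb F}=\bigoplus_{|I|=m}J_{\mathbb F}/(\bar f(\lambda_i):i\in I).$$

**Lemma 2.2.** *$\mathrm{Ext}^*_J(M_m,M_{m'})$ is torsion-free.*

*Proof.* Both $J$ and $M_m$ are polynomial rings, so $R\mathrm{Hom}_J(M_m,J)$ is a shift of $M_m$. It therefore suffices to treat Tor.

Let $J_s=\mathbb Z[x_1,\dots,x_s,f^{(s)},\bar f^{(s)}]$, with $f=f^{(s)}\prod(t-x_i)$ and $\bar f=\bar f^{(s)}\prod(t-x_i)$. Then
$$J_{s+1}=J_s[x]/(f^{(s)}(x),\bar f^{(s)}(x)).$$
Define the $J_s$-algebra $M^s_m$ by adjoining factorizations $f^{(s)}=ef'$ and $\bar f^{(s)}=e\bar f'$ with $\deg e=m$. It is zero unless $0\le m\le a-s$.

Call a complex over $J_s$ *admissible* if it is built from shifts of the $M^s_m$ by taking cones of maps that vanish over $\mathbb F$. By induction such a complex has torsion-free homology, since these maps must vanish on homology.

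We claim that $-\otimes^L_{J_s}J_{s+1}$ preserves admissibility. It suffices to check $M^s_m$. The homology of its image is the Koszul homology of $(e(x)f'(x),\,e(x)\bar f'(x))$ on $R=M^s_m[x]$. The pair $f'(x),\bar f'(x)$ is regular or generates the unit ideal. Hence $H_2=0$ and $H_1\cong R/e(x)$, and there is an exact sequence
$$0\to R/(f'(x),\bar f'(x))\xrightarrow{e(x)}H_0\to R/e(x)\to0.$$
Here $R/e(x)=M^{s+1}_{m-1}$ and $R/(f'(x),\bar f'(x))=M^{s+1}_m$.

Over $\mathbb F$ we are restricting coordinate modules to coordinate hyperplanes, so the complex is the direct sum of its homology groups. The exact sequence also splits there, because $e(x)$ is zero or invertible on each summand. This proves the claim.

Thus $M_m\otimes^L_JJ_{m'}$ is admissible. Since $J_{m'}$ is free over $M_{m'}$, the lemma follows. ∎

**Lemma 2.3.** *Suppose the homology of a bounded complex $C$ of graded $J$-modules has a finite filtration whose subquotients are shifts of $M_{m_1},\dots,M_{m_n}$. If $d_\xi(C_{\mathbb F})=\sum_i d_\xi((M_{m_i})_{\mathbb F})$ for all $\xi$, then $C$ is standard.*

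*Proof.* The complex is obtained by attaching these modules one at a time by cones. Fiber dimension is subadditive in a cone, with equality only if the attaching map vanishes on the fiber. So every attaching map vanishes on all fibers. Inductively, each is a map between standard complexes. It vanishes over $\mathbb F$ by Lemma 2.1, and hence vanishes by Lemma 2.2. ∎

## 3. Graphs and exact triangles

### 3.1 Facts about foams

A diagram of a knotted web, which we call a *graph*, has a complex of webs and foams over $\mathbb Z[P]$. We use the following facts. They are collected, with their original sources, in [W1, §2].

**(F1)** The dots at a point of an edge labeled $c$ are the coefficients of a monic polynomial of degree $c$. These polynomials multiply at vertices and equal $P$ on an $N$-edge. Up to homotopy they are constant along an edge. On a 1-edge we write the polynomial as $t-x$.

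**(F2)** Up to homotopy equivalence and shift, the complex is invariant under associativity moves and under isotopy with non-rigid vertices. A positive curl on a $c$-edge contributes $h^cq^{-c(N-c+1)}$. A positive twist of a $(c,d)$-fork contributes $q^{cd}$. Reidemeister II and III moves, fork slides and associativity contribute no shift. The equivalences are local, so they commute up to homotopy with the polynomials of all surviving edges.

**(F3)** Splitting an edge into edges labeled $c,d$ and merging them again extends scalars along $\mathbb Z[g]\to\mathbb Z[g',g'']$, $g=g'g''$, with shift $q^{-cd}$. A bigon with sides $N$ and $N-c$ on a $c$-edge can be erased. The square-switch relations hold as isomorphisms.

**(F4)** A crossing of a $c$-edge with an $N$-edge is a single planar web, independent of the sign of the crossing, shifted by $(hq^{-1})^{\pm c}$. *We omit this shift.* An $N$-edge can then be moved anywhere, through other edges, with no shift, because graded ranks of planar webs are symmetric in $q\leftrightarrow q^{-1}$. The omitted shift reappears when a strand slides past an endpoint of an $N$-edge.

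**(F5)** The positive and negative crossings of a 1-edge with a $c$-edge, $0<c<N$, are
$$V_0\xrightarrow{\chi}hq^{-1}V_1,\qquad h^{-1}qV_1\xrightarrow{\bar\chi}V_0.$$
Here $V_0$ merges the two edges and splits them again, and $V_1$ has one rung labeled $c-1$. After choosing the sign of $\bar\chi$, both composites equal $x'-x$, the outgoing minus the incoming variable of the 1-edge. (This is the dot-sliding homotopy; see [RW, Proposition 5.7] and [W1, Proposition 2.18].)

Suppose a graph consists of a link and an $N$-edge joining two points of one component. The two arcs of that component are then oppositely oriented, with labels $c$ and $N-c$. We can shrink either arc, make the $N$-edge parallel to it, and erase the bigon. So the graph has the complex of the link, labeled and oriented according to either arc.

In particular, reversing a component and replacing $c$ by $N-c$ changes the complex only by a shift. It also leaves $\mathcal R_N$ unchanged, since $\Phi_c^{-1}$ is conjugate to $\Phi_{N-c}$. These equivalences respect the action at one basepoint. Indeed, isotopies can avoid one marked point, and moving it past an end of the $N$-edge only exchanges its polynomial $g$ with $P/g$.

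### 3.2 Arcs

Draw a disc with boundary points $1,2,3$ along the top from left to right, $0$ at the bottom left, and $\infty$ at the bottom right. View it as the equatorial section of a ball.

An **arc** is an isotopy class of embedded paths from $0$ to one of $1,2,3$ in the boundary sphere punctured at $0,1,2,3$. Arcs are classified by slopes $r/p\in\mathbb Q\cup\{1/0\}$, and we put $|r/p|=p\ge0$. The equatorial arcs to $1$ and $3$ have slopes $1/0$ and $0/1$. The arcs to $2$ in the front and back hemispheres have slopes $\pm1/1$.

An arc ends at $1$ if $p$ is even, at $3$ if $r$ is even, and at $2$ otherwise. The three arcs of a Farey triangle are disjoint and have different endpoints.

Fix $n_1=a$ and $n_2,n_3\ge a$ with $n_2+n_3=N$. Given arcs $\gamma_i$ and weights $d_i\ge0$ with sum $a$, form the following graph.

- An $N$-edge runs from $\infty$ to the center. There it splits into three *legs*, which run radially to $1,2,3$.
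- An $a$-edge, the *reservoir*, enters at $0$ and runs radially inward.
- On the $i$th of a sequence of concentric spheres, numbered outward, a $d_i$-edge leaves the reservoir, follows $\gamma_i$, and merges into a leg. Leg $\ell$ ends with label $n_\ell$.
- Outside the disc, a planar *cap* joins $1$ to $0$ around the left. It also merges $2$ and $3$ into an $N$-edge, which returns to $\infty$ around the right.

Denote the equivariant complex by $C(\gamma_1^{(d_1)},\dots,\gamma_s^{(d_s)})$, omitting weights equal to 1. Let $g_1=f,g_2,g_3$ be the polynomials on the cap at $1,2,3$. The complex is a complex of modules over
$$B=\mathbb Z[f,g_2,g_3].$$
Map $J\to B$ by sending $\bar f$ to the quotient of $g_2g_3$ on division by $f$. This induces the usual action of $J$ at a basepoint on the $a$-edge of the cap. Moves inside the disc are $B$-linear. Until §7, equivalences are usually stated up to shift.

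By (F2), disjoint or equal arcs can be reordered. By (F3), $C(\gamma^{(d)},\gamma^{(d')},\dots)$ is obtained from $C(\gamma^{(d+d')},\dots)$ by extension of scalars. In particular it is a direct sum of shifted copies of the latter.

Suppose $\gamma=r/p$ ends on a leg $\ell$ with $n_\ell=a$. Then the inner part of that leg disappears in $C(\gamma^{(a)})$. The graph is the two-bridge link of slope $r/p$, with an $N$-edge attached as in §3.1.

Two-bridge links are invertible and their components can be interchanged. So, after complementing labels, every link in Theorem A has $J$-linear complex $C(\gamma^{(a)})$ for some $\gamma\in(0,1)$. Here $a=\min(c,N-c)$. For a knot $\{n_2,n_3\}=\{a,N-a\}$, and for a link with second label $a'$ we have $\{n_2,n_3\}=\{a',N-a'\}$. The omitted case $a=0$ reduces to an unknot.

### 3.3 The triangle

For the next lemma, take a reservoir labeled 1, any positive labels $n_1,n_2,n_3$ with sum $N+1$, and no cap. Let $W_L$ and $W_R$ be the planar webs for the arcs $1/0$ and $0/1$. Let $W_\pm$ be the diagram in which the 1-edge crosses leg 1 with sign $\pm$ and joins leg 2. Write $x$ for the variable at $0$, $b$ for the polynomial at $2$, and $n=n_2$.

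**Lemma 3.1.** *There are equivalences*
$$W_+\simeq(W_R\xrightarrow{u}hq^{-n}W_L),\qquad W_-\simeq(h^{-1}q^nW_L\xrightarrow{v}W_R),$$
*with $uv=b(x)$ and $vu=b(x)$.*

*Proof.* Resolve the crossing by (F5), and call the resulting webs $V_0,V_1$. By (F3),
$$V_1\cong W_L[x']/(b(x')),\qquad V_0\cong W_R\oplus[n-1]W_L,$$
where $[n-1]$ is the balanced quantum integer. Here a square switch identifies $W_R$ with the web in which the 1-edge joins the common stem of legs 1 and 2. Gluing that web to the reverse of $W_L$ gives a theta graph. Its graded rank shows that morphisms between $W_L$ and $W_R$, in either direction, have degree at least $n$.

Put $V'=\bigoplus_{s=0}^{n-2}W_Lx'^s$ and $\kappa=(b(x')-b(x))/(x'-x)$. Then
$$V_1=W_L\kappa\oplus V'=W_L\cdot1\oplus(x'-x)V'.$$
The map $\chi\bar\chi=x'-x$ takes $V'$ isomorphically to $(x'-x)V'$ and takes $\kappa$ to $-b(x)$. So $\bar\chi|_{V'}$ is split injective, with a retraction given by $\chi$ followed by projection to $(x'-x)V'$.

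By the degree bound, this injection lands in $[n-1]W_L$ and the retraction kills $W_R$. The injection is then an isomorphism onto $[n-1]W_L$, because the two objects are isomorphic and their degree zero endomorphisms have finite rank.

Both $\chi$ and $\bar\chi$ are now block diagonal. Gaussian elimination gives the two complexes, with $u=\chi|_{W_R}$ and $v=-\bar\chi\kappa$. Each composite is $-\kappa\cdot(x'-x)=b(x)$. ∎

**Proposition 3.2.** *Let $\alpha,\beta$ be Farey neighbors, and let $\gamma,\gamma'$ be the two arcs completing them to a triangle. Let $\Sigma$ be any list of arcs of total weight $a-1$. After possibly exchanging the names $\alpha,\beta$, there are homogeneous $B$-linear maps*
$$u:C(\alpha,\Sigma)\to C(\beta,\Sigma),\qquad v:C(\beta,\Sigma)\to C(\alpha,\Sigma)$$
*with $\mathrm{Cone}(u)\simeq C(\gamma,\Sigma)$ and $\mathrm{Cone}(v)\simeq C(\gamma',\Sigma)$.*

*Up to homotopy they commute with the innermost variable $x$ and with the polynomials of $\Sigma$, and both composites are $b(x)$. Here $\gamma$ ends on leg $\ell$, and $b$ is $g_\ell$ divided by the polynomials of the arcs of $\Sigma$ ending on that leg.*

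*Proof.* Choose an orientation-preserving homeomorphism of the punctured sphere that fixes $0$ and takes $\{1/0,0/1\}$ to $\{\alpha,\beta\}$. It takes $\{\pm1/1\}$ to $\{\gamma,\gamma'\}$. Surround the diagrams of Lemma 3.1 by a corresponding braid, then by $\Sigma$ and the cap, and use (F1), (F2) and (F4). The three inner labels are positive because $n_1,n_2,n_3\ge a$. ∎

### 3.4 The first Farey triangle

For $m+k\le a$ define a $B$-algebra
$$M_{m,k}=\mathbb Z[e,f_2,f_3,g_2',g_3'],\qquad f=ef_2f_3,\quad g_2=ef_2g_2',\quad g_3=ef_3g_3',$$
where $\deg e=m$ and $\deg f_3=k$. It is finite and free over $M_m$, through $f'=f_2f_3$ and $\bar f'=g_2'g_3'$.

**Lemma 3.3.** *In the derived category of $B$-modules, up to shifts of summands,*
$$C\big((1/1)^{(j)},(0/1)^{(k)}\big)\simeq M_{0,k},\qquad C\big((1/2)^{(a)}\big)\simeq\bigoplus_{k=0}^aM_{0,k}.$$

*Proof.* In the first graph, the $j$-edge crosses leg 1 once, positively. Slide the vertex of the reservoir backward along the cap and through this crossing. This leaves a positive curl on the $j$-edge and a positive twist of a $(j,k)$-fork, with total shift $h^jq^{-j(N-a+1)}$. What remains is a theta graph with edge polynomials $f_2,f_3,g_2',g_3'$. So the homology is $M_{0,k}$, in a single degree.

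The second graph is the positive Hopf link labeled $a,n_2$. By [W1, Lemma 3.4, proof of Theorem 3.5, Proposition 5.2], resolving one crossing gives subcomplexes $C_{\ge j}$, $0\le j\le a$, such that $C_{\ge j}/C_{>j}$ has homology $M_{0,a-j}$ in degree $2j$ only. The attaching maps lie in Ext groups of negative degree, so they vanish. ∎

## 4. The generic computation

Over $\mathbb F$ the polynomial $f$ has distinct roots. So each complex splits in the derived category according to how the $\lambda_i$ are distributed among the polynomials of the arcs.

**Lemma 4.1.** *The summand $E(\gamma_1,\dots,\gamma_a)$ of $C(\gamma_1,\dots,\gamma_a)_{\mathbb F}$ on which the variable of $\gamma_i$ equals $\lambda_i$ does not depend on the radial order of the arcs.*

*Proof.* Two consecutive layers can be exchanged using (F2), (F4) and crossing changes between two different 1-edges. The identity of $V_0$ defines a chain map from the positive crossing to the negative one, commuting with the incoming variables. By (F5), its cone is equivalent to the cone of their difference on $V_1$, which is now a pair of parallel strands. So this difference acts as zero on the homology of the cone. Over $\mathbb F$ it acts invertibly on both crossing complexes. Hence the cone is acyclic over $\mathbb F$. ∎

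By (F3), each summand of a complex with general weights is also some $E(\gamma_1,\dots,\gamma_a)$, where $\gamma_i$ is the arc whose polynomial vanishes at $\lambda_i$.

The elements $y_i=g_2(\lambda_i)$ and $z_i=g_3(\lambda_i)$ are part of a coordinate system on $B_{\mathbb F}$. For $p=|\gamma|$ and $\nu=\lfloor(p-1)/2\rfloor$, define a sum of coordinate modules over $\mathbb F[y,z]$:
$$\Omega(\gamma)=\mathbb F^{\nu}\oplus\begin{cases}\mathbb F[y]\oplus\mathbb F[z]&\gamma\text{ ends on leg }1,\\ \mathbb F[z]&\gamma\text{ ends on leg }2,\\ \mathbb F[y]&\gamma\text{ ends on leg }3.\end{cases}$$
In each case its fiber at the origin has dimension $2p$. Regard $\Omega(\gamma_1)\boxtimes\dots\boxtimes\Omega(\gamma_a)$ as a $B_{\mathbb F}$-module by adjoining the remaining coordinates freely.

**Proposition 4.2.**

(a) *For arcs $\gamma_i\in[0,1]$, we have $E(\gamma_1,\dots,\gamma_a)\simeq\Omega(\gamma_1)\boxtimes\dots\boxtimes\Omega(\gamma_a)$, up to shifts of summands.*

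(b) *In Proposition 3.2, let $\alpha,\beta$ and $\Sigma$ lie in $[0,1]$, and let $\gamma$ be the mediant of $\alpha,\beta$. Let $u:E'\to E''$ be a summand of $u_{\mathbb F}$ on which $x=\lambda_i$.*

- *If $\gamma$ ends on leg 1, then $u=0$.*
- *If $\gamma$ ends on leg 2, let $T'\subset E'$ and $T''\subset E''$ be the sums of the summands with $i$th factor $\mathbb F[y]$. Then $u$ is $y_i$ times an isomorphism $T'\to T''$, and its other components vanish.*
- *If $\gamma$ ends on leg 3, the same holds with $z$ in place of $y$.*

*Proof.* **Step 1.** Assume that (a) holds for $E'$ and $E''$, and that $u$ vanishes on the fibers at all points with $y_i=z_i=0$. We deduce (b), and (a) for the cone.

By Lemma 2.1, $u\in(y_i,z_i)\,\mathrm{Ext}^*(E',E'')$. Both $y_i$ and $z_i$ kill every component of this group, except those where the two $i$th factors are both $\mathbb F[y]$ or both $\mathbb F[z]$. If $\gamma$ ends on leg 1, then $\alpha,\beta$ end on legs 2 and 3, and there are no such components. So $u=0$.

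If $\gamma$ ends on leg 2, we get $u=y_i\theta$ with $\theta:T'\to T''$. On these summands $b(x)$ is a nonzero scalar times $y_i$. Also $y_i$ is a nonzerodivisor on the Ext groups among $T'$ and $T''$. So the identities $vu=b(x)$ and $uv=b(x)$ show that $\theta$ is invertible. In the cone, the two factors $\mathbb F[y]$ are replaced by one factor $\mathbb F$. Leg 3 is symmetric. In every case the new $i$th factor is $\Omega(\gamma)$.

**Step 2.** Suppose all $\gamma_i\in\{0/1,1/1,1/2\}$. Lemma 3.3 gives (a) when no entry is $1/2$, and also when every entry is $1/2$.

At any point $\xi$, the fiber dimension for a tuple with an entry $1/2$ is at most the sum of the dimensions obtained by replacing that entry by $0/1$ and by $1/1$. Expand all entries of $(1/2,\dots,1/2)$ in this way, in any order. By Lemma 3.3 the resulting bound is an equality. Hence each of these inequalities is an equality, and each map $u$ vanishes on all fibers. Step 1 now applies, by induction on the number of entries $1/2$.

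**Step 3.** Induct on $\sum|\gamma_j|$. If $|\gamma_i|\ge3$, make that arc innermost by Lemma 4.1, and write it as the mediant of $\alpha,\beta$. The opposite arc $\gamma'$ lies in $[0,1]$ and satisfies $|\gamma'|=\big||\alpha|-|\beta|\big|$. So (a) is known for the source, target and cone of $v$.

At a point with $y_i=z_i=0$, their fibers have dimensions
$$2|\beta|D,\qquad 2|\alpha|D,\qquad 2\big||\alpha|-|\beta|\big|D$$
for a common integer $D$. Therefore $v$ is injective or surjective on this fiber. Both $uv$ and $vu$ vanish on it, since $b(x)$ is a multiple of $y_i$, of $z_i$, or of $f(\lambda_i)=0$. Hence $u$ vanishes on the fiber, and Step 1 applies. ∎

## 5. The integral computation

**Theorem 5.1.** *For all Farey neighbors $\alpha,\beta\in[0,1]$ and all $i+j=a$, the complex $C(\alpha^{(i)},\beta^{(j)})$ is $J$-linearly homotopy equivalent to a finite direct sum of shifts of free resolutions of the modules $M_m$.*

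We first prove that these complexes are standard. For the pair $(1/1,0/1)$ this is Lemma 3.3, since $M_{0,k}$ is free over $M_0=J$.

Assume it for $(\alpha,\beta)$, and let $\gamma$ be the mediant. We show by induction on $l$ that every $C(\alpha^{(i)},\beta^{(j)},\gamma^{(l)})$ is standard. This gives the statement for $(\alpha,\gamma)$ and $(\gamma,\beta)$, and so for all Farey pairs in $[0,1]$.

Take $\Sigma=(\alpha^{(i)},\beta^{(j)},\gamma^{(l)})$ with $i+j+l=a-1$. By induction, the source $C'$ and target $C''$ of the map $u$ in Proposition 3.2 are standard. We must understand its cone.

If $\gamma$ ends on leg 1, then $u_{\mathbb F}=0$. By Lemma 2.2, $u=0$ in the derived category of $J$-modules, so the cone is standard. Legs 2 and 3 are symmetric, so assume from now on that $\gamma$ ends on leg 2.

### Step 1. The support filtration

For a complex with total homology $H$, let $H^{\ge m}$ consist of the elements whose support has codimension at least $m$ in $\operatorname{Spec}J$. Put $G_m=H^{\ge m}/H^{\ge m+1}$.

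For a standard complex, $G_m$ is free over $M_m$. Every $J$-linear map between such modules is $M_m$-linear. Indeed $e=\gcd(f,\bar f)$, so $M_m$ lies in the fraction field of the image of $J$.

Let $G$ be $G_m(C')$ or $G_m(C'')$. By Proposition 4.2, $G_{\mathbb F}$ is a sum of coordinate modules having exactly $m$ factors $\mathbb F$. These coordinate rings are precisely the factors of $\widehat M_{\mathbb F}$, where $\widehat M=\prod_kM_{m,k}$. Their supports are distinct subspaces of equal dimension. Hence $\widehat M$ acts on $G_{\mathbb F}$, and all $B$-linear maps between these modules commute with it.

*We claim that $\widehat M$ preserves $G$.* Let $\Delta=\mathrm{Res}(f',\bar f')\in M_m$. It is either a unit or, up to sign, monic in the constant coefficient of $\bar f'$. So $M_m/\Delta$ is torsion-free, and
$$G=G_{\mathbb F}\cap G[\Delta^{-1}].\tag{5.1}$$
On $G$, the polynomial $e$ divides $g_2$ and $g_3$, and $(g_2/e)(g_3/e)=f'\bar f'$, because this holds on $G_{\mathbb F}$. Thus $G$ is a module over
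$$M_m[\tilde g_2,\tilde g_3]/(\tilde g_2\tilde g_3-f'\bar f').$$
After inverting $\Delta$, this ring equals $\widehat M[\Delta^{-1}]$. The reason is that a monic divisor of a product of two comaximal monic polynomials factors uniquely, locally on the base, into monic divisors of each. So $\widehat M$ preserves $G[\Delta^{-1}]$, and (5.1) proves the claim.

Consequently $G_m=\bigoplus_kG_{m,k}$, and $G_{m,k}$ is free over $M_{m,k}$ by (2.1).

### Step 2. Dividing the map

Fix $m,k$, and write $u:G'\to G''$ for the induced map on $G_{m,k}$. Over $\mathbb F$, the summands in $T'$ and $T''$ are those on which $x$ is a root of $f_3$. On them
$$y_i=g_2(x)=e(x)f_2(x)\,g_2'(x),$$
and $e(x)f_2(x)$ is invertible. By Proposition 4.2(b), $u$ is divisible by $g_2'(x)$ over $\mathbb F$.

Since $f(x)=0$, the operator $g_2'(x)$ is also invertible after inverting $\mathrm{Res}(f,g_2')$. Equation (5.1) holds for this resultant by the same argument. Therefore
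$$u=g_2'(x)\,\psi$$
for a unique homogeneous map $\psi:G'\to G''$. It is $M_{m,k}[x]$-linear, and $f_3(x)\psi=0$.

Let $\phi_\alpha,\phi_\beta,\phi_\gamma$ be the polynomials of $\Sigma$. Then $f=(t-x)\phi_\alpha\phi_\beta\phi_\gamma$ and $g_2=b\,\phi_\gamma$. So over $\mathbb F$,
$$v\psi=\frac{e(x)f_2(x)}{\phi_\gamma(x)}.\tag{5.2}$$

### Step 3. A quasi-inverse

We construct an $M_{m,k}$-linear map $\rho:G''\to G'$ with $\psi\rho\psi=\psi$.

By (F3), $H(C')=H_0[x]/(\phi^+(x))$. Here $H_0$ is the homology of $C(\alpha^{(i+1)},\beta^{(j)},\gamma^{(l)})$, and $\phi^+=(t-x)\phi_\alpha$ is the polynomial of its first arc. Define an endomorphism of $H(C')$ by
$$\tau'\Big(\sum_{s=0}^ic_sx^s\Big)=c_i\qquad(c_s\in H_0).$$
It commutes with $B$ and $\phi_\beta$. Define $\tau''$ on $H(C'')$ in the same way, using $\beta$. It commutes with $B$ and $(t-x)\phi_\beta$. Both maps pass to $G_{m,k}$.

Over $\mathbb F$, let $\pi_\lambda$ be the projection onto the eigenspace $x=\lambda$. Lagrange interpolation gives
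$$\pi_\lambda\tau'\pi_\lambda=\phi_\alpha(\lambda)^{-1}\pi_\lambda,\qquad\pi_\lambda\tau''\pi_\lambda=\phi_\beta(\lambda)^{-1}\pi_\lambda.$$
If $\mu\ne\lambda$, the image of $\pi_\mu\tau''\pi_\lambda$ is killed by $(\lambda-x)\phi_\beta(\lambda)$, hence by $\phi_\beta(\lambda)$. This remains true after applying $\tau'v$. But $\phi_\beta(\lambda)$ is invertible on the image of $\pi_\lambda$. So these cross terms vanish, and
$$\pi_\lambda\,\tau'v\tau''\,\pi_\lambda=\frac{v\,\pi_\lambda}{\phi_\alpha(\lambda)\phi_\beta(\lambda)}.\tag{5.3}$$

Write $(f_3(s)-f_3(t))/(s-t)=\sum_ns^n\kappa_n(t)$, and put
$$\rho=\sum_nx^n\,\tau'v\tau''\,\kappa_n(x).$$
This map is defined integrally, so we may check $\psi\rho\psi=\psi$ over $\mathbb F$.

The map $\psi$ vanishes off the eigenspaces for roots of $f_3$. The divided difference vanishes at two distinct roots of $f_3$, and equals the derivative $\dot f_3(\lambda)$ at $(\lambda,\lambda)$. By (5.3) and (5.2),
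$$\psi\rho\psi=\sum_\lambda\frac{\dot f_3(\lambda)\,e(\lambda)f_2(\lambda)}{\phi_\alpha(\lambda)\phi_\beta(\lambda)\phi_\gamma(\lambda)}\,\psi\pi_\lambda .$$
Wherever $\psi\pi_\lambda\neq0$, numerator and denominator both equal $\dot f(\lambda)$. Hence $\psi\rho\psi=\psi$.

### Step 4. The cone

By Step 3, the kernel, the cokernel and the image $I$ of $\psi$ are graded projective, hence free, over $M_{m,k}$. On $G'$ we have $\ker u=\ker\psi$, and there is an exact sequence
$$0\to I/g_2'(x)I\to\operatorname{coker}u\to\operatorname{coker}\psi\to0.$$

If $k=0$ then $I=0$. Otherwise $M_{m,k}[x]/(f_3(x))$ is a polynomial ring, and $I$ is free over it by (2.1). So $I/g_2'(x)I$ is free over
$$M_{m,k}[x]/(f_3(x),g_2'(x)).$$
This ring is finite and free over $M_{m+1}$, with $(t-x)e$ as the new common factor of $f$ and $\bar f$. Thus the kernel and cokernel of $u$ on each $G_m$ are filtered by shifts of $M_m$ and $M_{m+1}$.

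These kernels and cokernels form the first page of the spectral sequence of the filtered map $H(C')\to H(C'')$. By Proposition 4.2(b), over $\mathbb F$ this map is the direct sum of its graded pieces. So all higher differentials vanish over $\mathbb F$. They vanish integrally because the page is torsion-free.

Hence the homology of $\mathrm{Cone}(u)$ is filtered by shifts of the modules $M_m$. Again by Proposition 4.2(b), over $\mathbb F$ these pieces add up to exactly the summands of $\mathrm{Cone}(u)_{\mathbb F}$. By Lemma 2.3, the cone is standard.

The cone is a sum of $l+1$ shifted copies of $C(\alpha^{(i)},\beta^{(j)},\gamma^{(l+1)})$. The modules $G_m$ of one copy are summands of free $M_m$-modules, hence free. The fiber count of Lemma 2.3 holds for one copy, by dividing by $l+1$. So this complex is standard, and the induction is complete.

### Step 5. Homotopy equivalence

The complexes for $(1/1,0/1)$ are $J$-linearly homotopy equivalent to the free modules $M_{0,k}$, since the isotopy to a theta graph can avoid the one basepoint. All our other complexes arise from these by cones and summands in the homotopy category. So they are K-projective. Quasi-isomorphic K-projective complexes are homotopy equivalent, which proves Theorem 5.1. ∎

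## 6. Proofs of Theorem A and Theorem B(1)

Let $\mathcal L$ have complex $C=C(\gamma^{(a)})$ as in §3.2. Let $p=|\gamma|$ be its determinant and $\nu=\lfloor(p-1)/2\rfloor$. The multiplicity $\mu_m$ of $M_m$ in $C$ can be read from $C_{\mathbb F}\simeq\Omega(\gamma)^{\boxtimes a}$.

For a link this module is $\bigoplus_{m,k}(M_{m,k})_{\mathbb F}^{\,\nu^m}$. For a knot only $k=0$ occurs if $\gamma$ ends on leg 2, and only $k=a-m$ if it ends on leg 3. The rank of $M_{m,k}$ over $M_m$ is $\binom{a-m}{k}\binom{N-a-m}{n_3-m-k}$. Therefore
$$\mu_m=\nu^m\ \text{ for knots},\qquad\mu_m=\nu^m\binom{N-2m}{a'-m}\ \text{ for links}.\tag{6.1}$$

We now describe $\mathcal R_N(\mathcal L)$; compare [W1, Remark 4.7]. Multiply a representation by the character sending each meridian labeled $c$ to $e^{-c\pi i/N}$. This identifies $\mathcal R_N(\mathcal L)$ with the space of unitary representations in which such a meridian is an involution with $(-1)$-eigenspace of dimension $c$.

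The link group modulo the squares of meridians is dihedral of order $2p$. It has $\nu$ irreducible representations of dimension two, in which every meridian has eigenvalues $\pm1$. It also has two characters for a knot and four for a link. So $\mathcal R_N(\mathcal L)$ is a finite union of orbits $U(N)/Q$, where $Q$ is the product of the unitary groups of the multiplicity spaces.

Suppose the two-dimensional representations have multiplicities $d_1,\dots,d_\nu$ with sum $m$. The eigenspaces of the marked meridian give $Q\subset U(a)\times U(N-a)$. The induced map $J\to H^*(BQ)$ factors through $M_m$, with $e$ the product of the Chern polynomials of these $\nu$ multiplicity spaces.

Moreover $H^*(BQ)$ is free over $M_m$. Its rank is $\binom m{d_1,\dots,d_\nu}$ for a knot. For a link it is
$$\binom m{d_1,\dots,d_\nu}\binom{a-m}{i}\binom{N-a-m}{a'-m-i},$$
where $i$ is the multiplicity of the character that is $-1$ on both meridians. Summing over orbits gives (6.1). Hence, as $J$-modules,
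$$H^*_{U(N)}(\mathcal R_N(\mathcal L))=\bigoplus_QH^*(BQ)\cong\bigoplus_mM_m^{\mu_m}\cong KR_{U(N)}(\mathcal L).$$

The nonequivariant complex is $C\otimes_{\mathbb Z[P]}\mathbb Z$. The reduced complex is the image in it of the top class of the Grassmannian. On free $J$-modules this reduction is $q^{a(N-a)}(-\otimes_J\mathbb Z)$. So Theorem 5.1 gives
$$KR_N(\mathcal L)\cong\bigoplus_Q\mathrm{Tor}^{\mathbb Z[P]}(\mathbb Z,H^*(BQ)),\qquad\overline{KR}_N(\mathcal L)\cong\bigoplus_Q\mathrm{Tor}^{J}(\mathbb Z,H^*(BQ)).$$

For products of unitary groups $Q\subset\Gamma$, Gugenheim and May [GM, Theorem A] prove that
$$H^*(\Gamma/Q)\cong\mathrm{Tor}^{H^*(B\Gamma)}(\mathbb Z,H^*(BQ)).$$
This is $H^*(BQ)$-linear by [W1, Proposition 4.9]. Taking $\Gamma=U(N)$ and $\Gamma=U(a)\times U(N-a)$ proves Theorem A. ∎

For Theorem B(1), note that $\mathbb Z[e,f',\bar f]$ is free over $J$. The module $M_m$ is its quotient by the regular sequence formed by the $m$ coefficients of $\bar f\bmod e$. After applying $-\otimes_J\mathbb Z$ these coefficients vanish, because $e$ divides $t^a$ and hence $t^{N-a}$. So $\mathrm{Tor}^J(\mathbb Z,M_m)$ is free abelian of rank $2^m\binom am$. The total rank is
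$$\sum_m\binom am(2\nu)^m=p^a.\qquad∎$$

## 7. The Poincaré polynomial

Let $N\ge2a$, and let $K$ have slope $r/p\in(0,1)$ with $p$ odd. The braid generators $\sigma_1$ and $\sigma_2^{-1}$ on the three legs act on slopes by $r/p\mapsto r/(p+r)$ and $r/p\mapsto(r+p)/p$. Euclid's algorithm gives a word $w$ in these two letters with $r/p=\sigma_1w(1/0)$. Words are read from right to left, which is bottom to top.

In the braid $\sigma_1w$, give the label $a$ to the strand starting at the bottom left and to the strand ending at the top left. Give the third strand the label $N-a$. Let $\omega'$ be the signed number of crossings involving the third strand, and $\omega$ the signed number of the others.

Let the letters act linearly on homogeneous polynomials of degree $a$ in $\mathsf L,\mathsf R$. If the labels just above the crossing are $(n_1,n_2,n_3)$, put
$$\sigma_1(\mathsf L^j\mathsf R^k)=q^{n_1(n_2-j)}\,\mathsf R^k\prod_{s=0}^{j-1}(\mathsf R+hq^{2s-n_2}\mathsf L),$$
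$$\sigma_2^{-1}(\mathsf L^j\mathsf R^k)=q^{-n_3(n_2-k)}\,\mathsf L^j\prod_{s=0}^{k-1}(\mathsf L+h^{-1}q^{n_2-2s}\mathsf R).$$
These are a form of Wedrich's twist rules [We1]. With $(a,n_2,n_3)$ the labels at the top of $\sigma_1w$, put
$$\varepsilon(\mathsf L^j\mathsf R^k)=h^jq^{an_2-j(N+1)-(n_2-j)(n_3-k)}\prod_{s=0}^{j-1}(1+h^{-1}q^{2(n_2-s)})\prod_{s=0}^{k-1}(1+h^{-1}q^{2(n_3-s)}).$$

**Theorem 7.1.** *The Poincaré polynomial of $\overline{KR}_N(K^a)$ is*
$$h^{-a\omega}\,q^{a\omega(N-a+1)-a\omega'(N-a)}\;\frac{\varepsilon(w\,\mathsf L^a)}{\prod_{s=1}^a(1+h^{-1}q^{2s})}.\tag{7.1}$$

*Proof.* Let $W(j,k)$ be the planar web in which the reservoir splits into $a$ edges labeled 1, with $j$ of them joining leg 1 and $k$ joining leg 3. Record $W(j,k)$ by $\mathsf L^j\mathsf R^k$, and record an iterated cone by the sum of its terms.

*The twist rules.* Let $X(i,j,k)$ be $W(i,k)$ with $j$ further 1-edges. These cross leg 1 positively, below the $i$ attachments, and join leg 2. Fork slides and one fork twist give $\sigma_1W(j,k)\simeq q^{n_1(n_2-j)}X(0,j,k)$.

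Apply Lemma 3.1 to the lowest crossing of $X(i,j,k)$, with $n=n_2-j+1$. In the term $W_L$, slide the new vertex up leg 1 and undo $j-1$ positive fork twists. This gives
$$X(i,j,k)=X(i,j-1,k+1)+hq^{2(j-1)-n_2}X(i+1,j-1,k),$$
and hence the rule for $\sigma_1$. The rule for $\sigma_2^{-1}$ follows in the same way, exchanging left and right and using $W_-$.

*Closing up.* For a complex $X$ of $B$-modules, let $\Pi(X)$ be the Poincaré polynomial of $H(X\otimes^L_B\mathbb Q)$. By the proof of Lemma 3.3, capping off $\sigma_1W(j,k)$ gives the module $\mathbb Z[x_1,\dots,x_a,g_2',g_3']$. Its generator lies in degree
$$h^j\,q^{an_2-j(N+1)}\;q^{-\binom a2-a(N-a)-(n_2-j)(n_3-k)}.$$
Resolve it over $\mathbb Z[x_1,\dots,x_a,g_2,g_3]$ by the Koszul complex on the coefficients of $g_2\bmod f_2$ and $g_3\bmod f_3$. As in §6, these vanish after applying $-\otimes_B\mathbb Q$. So this module has
$$\Pi=q^{-a(N-a)}[a]!\;\varepsilon(\mathsf L^j\mathsf R^k),$$
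of total dimension $a!\,2^a$.

Capping off $\sigma_1w\,W(a,0)$ gives $[a]!\,C$, where $C=C(\gamma^{(a)})$ is computed from this braid diagram. By the twist rules it is an iterated cone of $p^a$ such modules.

*No cancellation.* Let $\gamma$ end on leg $\ell$. Then $B$ is a polynomial ring over $J$ on the coefficients of $g_\ell-f$, which have degrees $2,4,\dots,2a$. Sliding dots along $\gamma$ gives $B$-linear null-homotopies of these coefficients. Hence
$$\Pi(C)=\prod_{s=1}^a(1+h^{-1}q^{2s})\cdot\big(\text{Poincaré polynomial of }H(C\otimes_J^L\mathbb Q)\big).$$
This is a colored version of Rasmussen's total reduction [R2]. By Theorem B(1), $[a]!\,\Pi(C)$ has total dimension $a!\,2^ap^a$. This equals the sum of the dimensions of the $p^a$ pieces, so nothing cancels. Therefore $\Pi(C)=q^{-a(N-a)}\varepsilon(w\mathsf L^a)$.

*Normalization.* Shrinking the third strand as in §3.1 contributes $(hq^{-1})^{a\omega'}$, by (F4). It leaves a diagram of $K$ with writhe $\omega-\omega'$. So $C$ is the zero-framed complex shifted by
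$$(hq^{-1})^{a\omega'}\big(h^aq^{-a(N-a+1)}\big)^{\omega-\omega'}.$$
Remove this shift and insert the factor $q^{a(N-a)}$ of the reduced complex. The result is (7.1). ∎

*Proof of Theorem B(2) and (3).* Only one strand is labeled $N-a$, so every exponent in (7.1) is affine in $N$. Replace $q^N$ by $A$. The result agrees with $\mathcal P_a$ at $A=q^N$ for all large $N$, so it equals $\mathcal P_a$. This proves (2).

Now set $q=1$, keeping $A$. Let $\delta_\ell=1$ if position $\ell$ is occupied by the third strand, and $\delta_\ell=0$ otherwise. Then $\sigma_1$ acts by the substitution
$$\mathsf R\mapsto A^{\delta_1+\delta_2}\mathsf R,\qquad\mathsf L\mapsto A^{\delta_2}\mathsf R+h\mathsf L,$$
and $\sigma_2^{-1}$ acts by
$$\mathsf L\mapsto A^{-\delta_2-\delta_3}\mathsf L,\qquad\mathsf R\mapsto A^{-\delta_2}\mathsf L+h^{-1}\mathsf R.$$
The functional $\varepsilon$ becomes evaluation at
$$\mathsf L=hA^{-1}(1+h^{-1}A^{2\delta_2}),\qquad\mathsf R=A^{\delta_2-\delta_3}(1+h^{-1}A^{2\delta_3}).$$
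None of these depends on $a$. The prefactor and the denominator of (7.1) become the $a$th powers of their values for $a=1$. Hence $\mathcal P_a(A,1,h)=\mathcal P_1(A,1,h)^a$. ∎

**Example.** For the figure-eight knot, $w=\sigma_2^{-1}\sigma_1^2$ and $\omega=\omega'=1$. Formula (7.1) gives
$$\mathcal P_1=1+h^2A^{-2}(1+h^{-1}A^2q^{-2})(1+h^{-3}A^2q^2),$$
$$\begin{aligned}\mathcal P_2=1&+(1+q^2)h^2A^{-2}(1+h^{-1}A^2q^{-4})(1+h^{-3}A^2q^2)\\&+h^4A^{-4}q^4(1+h^{-1}A^2q^{-4})(1+h^{-1}A^2q^{-6})(1+h^{-3}A^2q^2)(1+h^{-3}A^2).\end{aligned}$$
The total dimensions are 5 and 25. Both polynomials are invariant under inverting all three variables, as amphichirality requires.
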